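# The Igusa form of weight 35 and the classification of maximal 2-reflective lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** An even lattice of signature $(n,2)$ is 2-reflective if it carries a non-constant automorphic form whose zeros lie on mirrors of vectors of norm 2. We prove that there are exactly 45 maximal 2-reflective lattices with $n\ge3$, and we find all their 2-reflective sublattices of odd index. The level of an arbitrary 2-reflective lattice divides $64\cdot27$, $64\cdot15$ or $64\cdot7$. The proof rests on a necessary and sufficient condition, which is a finite linear system in local densities. Two of the 45 lattices carry forms with compact divisor.

## 0. Introduction

The Igusa form $\chi_{35}$ lives on the type IV domain of $2U\oplus A_1$ and vanishes exactly on the mirrors of vectors of norm 2. Gritsenko and Nikulin [GN1] showed that it is both the denominator of a Lorentzian Kac–Moody superalgebra and the discriminant of a moduli space of K3 surfaces. They proposed to find the lattices which carry such a form, and conjectured that in rank at least 5 there are finitely many.

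Let $T$ be an even lattice of signature $(n,2)$ with $n\ge3$. Put $q(x)=(x,x)/2$ and $T_p=T\otimes\mathbb Z_p$. Determinants are taken in absolute value. A *root* is a vector $r$ with $q(r)=1$, and $H_r$ is its mirror. A root has *type II* if $(r,T)=2\mathbb Z$, and *type I* otherwise. The lattice is *2-reflective* if some non-constant holomorphic automorphic form, for a subgroup of finite index in $O^+(T)$, vanishes only on mirrors of roots. This property passes to even overlattices, so the first task is to find the *maximal* even lattices which have it.

Ma [Ma] proved finiteness for $n\ge7$. Wang [W2] proved it for $n\ge5$ and listed the lattices with $n\ge8$. In [W1] he classified the lattices $2U\oplus L$ where $L$ has roots, and left open the case where $L$ has none. For forms with zeros of bounded multiplicity, Li and Wang [LW] recently proved finiteness for all $n\ge3$, without a list. Many examples are constructed in [GN2]. We make no assumption on splittings, level or multiplicities.

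**Theorem 0.1.** *There are exactly 45 maximal 2-reflective lattices with $n\ge3$. They are the 32 lattices of Table 1 and the 13 lattices $2U\oplus L$ with*
$$L=A_6,\ D_6,\ E_6,\ A_1\oplus D_5,\ D_7,\ E_7,\ A_1\oplus E_6,\ E_8,\ A_1\oplus E_8,\ 2A_1\oplus E_8,\ 2E_8,\ A_1\oplus2E_8,\ 3E_8 .$$

The last 13 are the maximal members of the list in [W2], so we assume $n\le7$ in the proofs.

In the table, $[e,f,g]$ is the binary lattice with $q=ex^2+fxy+gy^2$. We write $\mathcal O_D$ for a maximal order of the indefinite quaternion algebra of discriminant $D$, with $q$ the reduced norm. Further,
$$S_{28}=\begin{pmatrix}-2&1&1&1\\1&2&0&0\\1&0&2&0\\1&0&0&2\end{pmatrix},\quad L_{36}=\begin{pmatrix}4&2&2\\2&4&1\\2&1&4\end{pmatrix},\quad L_{50}=\begin{pmatrix}4&1&1\\1&4&-1\\1&-1&4\end{pmatrix}.$$
The form has weight $k$ and multiplicities $a,b$ on roots of types I, II. We have $a=1$, except in the four rows where $a,b\ge0$ are arbitrary. A dash in the column $b$ means that there are no roots of type II. The auxiliary numbers $k_0,k_1$ are defined in Sect. 1 and refer to a root of type I.

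**Table 1.**

| No. | $n$ | lattice | $b$ | $k$ | $k_0,\ k_1$ | sublattices |
|---|---|---|---|---|---|---|
|1|3|$2U\oplus A_1$|any|$30a+5b$|$6a+2b,\ 16a$|$9,27^-,5,7$|
|2|3|$2U\oplus\langle4\rangle$|–|12|9, 4|3, 5|
|3|3|$2U\oplus\langle6\rangle$|–|12|3, 10|9, 5|
|4|3|$2U\oplus\langle10\rangle$|3|12|9, 4|3, 5|
|5|3|$U\oplus\langle-4\rangle\oplus A_2$|–|15|6, 10|9|
|6|3|$U\oplus\langle-6\rangle\oplus2A_1$|any|$6a+3b$|$3a+3b,\ 4a$|$3,9^-$|
|7|3|$U\oplus\langle-12\rangle\oplus A_2$|–|10|7/5, 48/5|3|
|8|3|$A_1\oplus\mathcal O_6$|3|3|3, 1||
|9|3|$A_1\oplus\mathcal O_{10}$|1|2|1, 2||
|10|4|$2U\oplus A_2$|–|45|12, 34|9|
|11|4|$2U\oplus2A_1$|any|$30a+4b$|$15a+4b,\ 16a$|$3,9^-$|
|12|4|$2U\oplus[2,2,2]$|–|12|9, 4|3|
|13|4|$2U\oplus[2,1,2]$|–|12|15/2, 11/2|3, 5|
|14|4|$2U\oplus[2,2,3]$|–|12|5, 8|5|
|15|4|$2U\oplus[2,0,3]$|3|12|15/2, 11/2|3|
|16|4|$U\oplus S_{28}$|–|15|6, 10||
|17|5|$2U\oplus A_3$|–|54|||
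|18|5|$2U\oplus3A_1$|any|$30a+3b$|$15a+3b,\ 16a$|3|
|19|5|$2U\oplus A_1\oplus A_2$|3|42|45/2, 41/2|$3,9^-$|
|20|5|$2U\oplus L_{36}$|–|12|105/13, 64/13|3|
|21|5|$2U\oplus L_{50}$|–|12|195/31, 208/31|5|
|22|5|$U\oplus S_{28}\oplus A_1$|3|12|27/4, 25/4||
|23|6|$2U\oplus A_4$|–|62||5|
|24|6|$2U\oplus D_4$|–|72|||
|25|6|$2U\oplus2A_2$|–|42|315/13, 244/13|$3,9^-$|
|26|6|$2U\oplus A_1\oplus A_3$|5|49|||
|27|6|$2U\oplus2A_1\oplus A_2$|3|39|294/13, 226/13|3|
|28|7|$2U\oplus A_5$|–|69|||
|29|7|$2U\oplus D_5$|–|88|||
|30|7|$2U\oplus A_1\oplus A_4$|7|55|||
|31|7|$2U\oplus A_1\oplus D_4$|9|63|||
|32|7|$2U\oplus A_1\oplus2A_2$|3|39|231/10, 169/10|3|

We say that $T_p$ has *shape* $p^h$ if its level divides $p^h$. We say that $T_3$ has shape $9^-$ (resp. $27^-$) if it is the orthogonal sum of $\langle-18\rangle$ (resp. $\langle-54\rangle$) and a lattice of level dividing 3.

**Theorem 0.2.** *Let $T$ be a proper sublattice of odd index in a lattice of Table 1. Then $T$ is 2-reflective if and only if it contains a root, the index is a power of one prime $p$, and $T_p$ has one of the shapes in the last column.*

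**Theorem 0.3.** *The level of every 2-reflective lattice with $n\ge3$ divides $64\cdot27$, $64\cdot15$ or $64\cdot7$.*

Thus the classification is complete after inverting 2. We do **not** enumerate the sublattices of even index. Theorem 0.3 confines them to an explicit finite set, and Theorem 1.1 decides each of them.

The method is to compute the weight of a form twice, on the whole domain and on a mirror. The Hodge index theorem shows that agreement of the two answers is also sufficient. Restriction to a mirror is the quasi-pullback of [BKPS]. Eisenstein coefficients were used to constrain reflective forms by Scheithauer [Sch], and degrees of Humbert surfaces were used to produce modular forms by van der Geer [vdG].

## 1. The weight of a divisor and the mirror equation

Let $M$ be an even lattice of signature $(m-2,2)$, $m\ge4$, and let $x>0$. Let $\psi=\bigotimes\psi_p$ be an even, locally constant, compactly supported function on $M\otimes\mathbb A_f$. Put
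$$\deg(\psi,x)=\frac{(2\pi)^{m/2}x^{m/2-1}}{2\,\Gamma(m/2)\sqrt{\det M}}\prod_p\delta_p(\psi_p,x),\qquad \delta_p(\psi_p,x)=\lim_{j\to\infty}p^j\!\!\int_{q(y)\equiv x\ (p^j)}\!\!\psi_p(y)\,dy,\tag{1.1}$$
where $M_p$ has volume 1, and extend linearly in $\psi$.

Let $\lambda$ be the line bundle of forms of weight one. Siegel's formula ([Si]; see also [Ku]) says that (1.1) is the volume of $\sum_{\pm y,\ q(y)=x}\psi(y)H_y$ divided by the volume of the modular variety, both taken with respect to $c_1(\lambda)$. If the Baily–Borel boundary has codimension at least two, the divisor of a form of weight $k$ has degree $k$ in this sense.

A *multiplicity function* is a non-zero, even, locally constant function $\varphi\ge0$ with rational values on the set of roots of $T\otimes\widehat{\mathbb Z}$. By strong approximation the roots of $T$ are dense in this set. Put
$$D_\varphi=\sum_{\pm r}\varphi(r)H_r,\qquad k=\deg(\varphi,1).$$
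For a root $r$, apply (1.1) to the lattice $K=r^\perp$ and put
$$k_0(r)=\deg(\varphi|_{r^\perp},1),\qquad k_1(r)=2\deg\big(y\mapsto\varphi(\tfrac r2+y),\tfrac34\big).$$

We call $T$ *exceptional* if $T\otimes\mathbb Q\cong(2U\oplus A_1)\otimes\mathbb Q$. In this case choose a lattice $\Lambda\cong2U$ in $K\otimes\mathbb Q$ and put
$$k_2(r)=24\cdot\operatorname*{mean}_J\int_{J\otimes\mathbb Q}\varphi(r+y)\,dy .$$
Here $J$ runs over one of the two families of primitive isotropic planes of $\Lambda\otimes\widehat{\mathbb Z}$, and $J$ has volume 1. This is the integral against the invariant measure of the isotropic cone. So it does not depend on the family, and its factor at $p$ is proportional to $\delta_p(\varphi(r+\cdot),0)/\sqrt{\det K}$. If $T$ is not exceptional, put $k_2=0$.

**Theorem 1.1.** *A multiple of $D_\varphi$ is the divisor of an automorphic form if and only if*
$$k+\varphi(r)=k_0(r)+k_1(r)+k_2(r)\quad\text{for every root } r.\tag{1.2}$$

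*Proof.* Suppose that $F$ has divisor $D_\varphi$. Then $F$ has weight $k$. The restriction of $F(\omega)/(\omega,r)^{\varphi(r)}$ to $H_r$ has weight $k+\varphi(r)$. Another mirror $H_s$ meets $H_r$ exactly when $(r,s)\in\{0,\pm1\}$, so the divisor of the restriction has degree $k_0+k_1$. This proves (1.2) unless $H_r$ has boundary divisors, which happens only in the exceptional case.

In that case $H_r=\mathbb H\times\mathbb H$. Let $\mu_J$ be the order of $F$ along the boundary component attached to an isotropic plane $J\subset r^\perp$, in the parameter defined by $J\cap\Lambda$. The leading Fourier–Jacobi coefficient is a theta function whose index is proportional to $\mu_J$. Its zeros come from the roots in $J^\perp$, which are the roots $\pm r+y$ with $y\in J$. Counting zeros in a period parallelogram gives $\mu_J=2\int\varphi(r+y)\,dy$. In the valence formula on one factor $\mathbb H$, the cusps contribute 12 times the mean of $\mu_J$, which is $k_2$. (For $\Delta_5$ the equation reads $5+1=24\cdot\frac14$.)

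Conversely, assume (1.2). Let $X$ be the quotient by a neat congruence subgroup preserving $\varphi$. Cut its Baily–Borel compactification by $n-2$ general hyperplanes. The resulting surface avoids the boundary, unless $n=3$ and the Witt index is two. In that case it meets the boundary curves in finitely many points, and we replace these by the elliptic curves $E_i$ of the toroidal compactification. In all cases we obtain a smooth projective surface $Y$ on which $\lambda$ is nef and big.

Choose $c_i$ so that $Z=\overline D_\varphi|_Y+\sum c_iE_i-k\lambda$ is orthogonal to every $E_i$. This is the relation between the index and the zeros of a theta function, so the $c_i$ are the numbers $\mu_J$ above, in local units. In the non-exceptional case no mirror meets the $E_i$.

We have $Z\cdot\lambda=0$ by the definition of $k$. The normal bundle of a mirror is $\lambda^{-1}$. Hence the intersection of $Z$ with a mirror is proportional to $k_0+k_1+k_2-\varphi(r)-k=0$. Thus $Z^2=0$, and $Z$ is numerically trivial by the Hodge index theorem.

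By the Lefschetz theorem for smooth quasi-projective varieties [GM], the map $H^2(X,\mathbb Q)\to H^2(X\cap Y,\mathbb Q)$ is injective. So $D_\varphi-k\lambda$ is cohomologically trivial on $X$. Property (T) gives $H^1(X,\mathbb Q)=0$, so this class is torsion in $\operatorname{Pic}X$. The resulting section of a power of $\lambda$ is an automorphic form by the Koecher principle. ∎

**Lemma 1.2.** *Let $T$ be 2-reflective.*

1. *Equation (1.2) has a solution which depends only on the $O(T_2)$-orbit of a root. If $T_2$ is maximal, it is given by two numbers $a,b$.*
2. *The same function of the 2-component is a solution for every even overlattice of odd index.*
3. *If a solution is integer-valued, then $2k\in\mathbb Z$. If moreover $n=3$ and the Witt index is one, then $k\ge1$.*

*Proof.* Multiply the translates of a form under $O^+(T)$. By strong approximation for the spin groups of $T$ and $r^\perp$, the multiplicities of the product extend to a multiplicity function. Equation (1.2) extends by continuity to adelic roots. It is linear and invariant under $\prod_pO(T_p)$, so we may average over this group.

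By Witt's theorem over local rings [Kn], $O(T_p)$ is transitive on the roots with $(r,T_p)=\mathbb Z_p$. In a maximal $T_2$, two roots of type II have maximal, hence isometric, complements. This proves (1). Averaging on the overlattice proves (2).

For (3), a root of the form of Theorem 1.1 is a holomorphic form of weight $k$ with a multiplier system. For $n\ge3$ such systems exist only if $2k\in\mathbb Z$, by theorems of Deligne and Kneser; see [H]. A form of singular weight $(n-2)/2$ has Fourier coefficients only at isotropic vectors [Bo]. This is impossible in Witt index one. ∎

**Computing the densities.** Let $p$ be odd, and let $M^0$ be the unimodular Jordan component of $M_p$. The *sign* of a form of even rank over $\mathbb F_p$ is $+1$ if it is split and $-1$ otherwise. For a unit $x$,
$$\delta_p(M,x)=\begin{cases}1-\varepsilon p^{-l},&\operatorname{rk}M^0=2l,\ \ \varepsilon\text{ the sign of }M^0,\\ 1+\eta p^{-l},&\operatorname{rk}M^0=2l+1,\ \ \eta\text{ the sign of }M^0\oplus\langle-2x\rangle.\end{cases}\tag{1.3}$$
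If $K_3=K^0\oplus K^1(3)\oplus\cdots$, then
$$\delta_3(K,\tfrac34)=3^{1-\operatorname{rk}K^0}\Big(\#\{0\ne y\in K^0/3:\ q(y)=0\}+\delta_3(K^1,1)\Big).\tag{1.4}$$
At $p=2$ one counts solutions modulo 8.

The Euler products are given by the following classical values. Write $\zeta_d=\zeta_{\mathbb Q(\sqrt d)}(-1)$ and $\zeta_1=1/144$. Then $L(2,\chi_D)=24\pi^2\zeta_dD^{-3/2}$, where $D$ is the discriminant.

|$d$|2|3|5|6|7|10|13|15|17|21|22|33|105|
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
|$\zeta_d$|1/12|1/6|1/30|1/2|2/3|7/6|1/6|2|1/3|1/3|23/6|1|6|

Also $L(3,\chi_{-D})=\frac23\pi^3B_DD^{-5/2}$, where $B_D=\frac23,\frac32,\frac{48}7,9,48,90,138$ for $D=3,4,7,8,15,20,24$. The weights quoted below are the values of (1.1) obtained from these data.

## 2. The maximal lattices

We use three known results.

**(W)** [W1, Theorems 1.2, 6.2] Let $L$ be positive definite of rank at most 5. If its genus represents 2, then $2U\oplus L$ is 2-reflective exactly when $L$ is a root lattice occurring in Table 1, or $4A_1$, $5A_1$, $2A_1\oplus A_3$. If its genus does not represent 2, then a 2-reflective form has weight $12a$ and an isotropic Weyl vector.

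**(L)** If a 2-reflective form on $U\oplus S$ vanishes on the mirror of a root of $S$, then $S$ is an elliptic or parabolic 2-reflective hyperbolic lattice [Lo, Corollary 5.11]. The anisotropic lattices of this kind have determinants $12,20,24,36,44,108$ in rank 3 and $28,60$ in rank 4, one lattice for each ([N1], [V]; Gram matrices are in [R]).

**(P)** For $t>1$, the lattice $U\oplus\langle2t\rangle$ is parabolic 2-reflective only if $t\in\{2,3,4,5,7,9,13,25\}$ ([Me]; see also [BM]).

A maximal lattice is determined by its rational space, and every primitive isotropic vector in it splits off a copy of $U$.

### The case $n=3$

Let $d$ be the squarefree part of $2\det T$, and $\chi$ the character of $\mathbb Q(\sqrt d)$. For an odd $p\mid d$, let $\varepsilon_p$ be the sign of $T_p^0$. Call $p$ *ramified* if $T\otimes\mathbb Q_p$ has Witt index one. An odd $p$ is ramified when $\varepsilon_p=-1$ or $p^2\mid\det T$. The number of ramified primes is even.

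We write the terms of (1.2) as follows.

- The roots of types I and II have degrees $u$ and $\rho u$.
- On a mirror of type II they contribute $y$ and $\sigma y$.
- On a mirror of type I they contribute $z$ and $\rho y$.

Formula (1.1) gives
$$u=c\,\zeta_d\prod_{p\mid d}\frac1{p^2+\varepsilon_p}\prod_{p^2\mid\det T}\frac{p-\chi(p)}{p^2+\chi(p)},\qquad uz=c_0P_0+c_1P_1,\qquad uy=c'P_0,\tag{2.1}$$
with products over odd $p$ and constants from Table 2. The pair $(P_0,P_1)$ is the product of the following local factors.

- For $p\mid d$, $p\ge5$: $\Big(\frac{p+\varepsilon_p(\frac{-1}p)}{p^2+\varepsilon_p},\frac{p+\varepsilon_p(\frac{-3}p)}{p^2+\varepsilon_p}\Big)$.
- For $p^2\mid\det T$, $p\ge5$: $\big(\frac1{p^2+1},\frac1{p^2+1}\big)$.
- If $3\nmid\det T$: $(1,1+\chi(3)/3)$.
- If $3\mid d$: $\Big(\frac{3-\varepsilon_3}{9+\varepsilon_3},\frac{9+\varepsilon_3(\frac{d/3}3)}{3(9+\varepsilon_3)}\Big)$.
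- If $9\mid\det T$: $(\frac1{10},\frac1{30})$ for $\chi(3)=1$, and $(\frac1{10},\frac4{15})$ for $\chi(3)=-1$.

**Table 2.** The prime 2 is ramified in rows B, F, G, H. Rows A–C have no roots of type II.

|row|$T_2$|$d\bmod8$|$c$|$c_0$|$c_1$|$c'$|$\rho$|$\sigma$|
|---|---|---|---|---|---|---|---|---|
|A|$2U\oplus\langle2d\rangle$|2; 6|144|108; 84|72||||
|B|$U\oplus A_2\oplus\langle-6d\rangle$|2; 6|240|140; 180|360||||
|C|$2U\oplus\langle2d\rangle$|3, 7|720|180|360||||
|D|$2U\oplus\langle2d\rangle$|1|4320|180|360|360|1/6|0|
|E|$2U\oplus\langle2d\rangle$|5|7200|180|360|600|1/10|0|
|F|$U\oplus A_2(2)\oplus\langle-6d\rangle$|1|1728|36|72|144|1/12|0|
|G|$U\oplus A_2(2)\oplus\langle-6d\rangle$|5|2880|36|72|48|1/4|0|
|H|$U\oplus A_2(2)\oplus\langle-6d\rangle$|3, 7|288|36|72|72|1/2|2/3|

No. 1 carries $\chi_{35}$ and $\Delta_5$. For every other maximal lattice, (1.2) reads $z=u+1$ in rows A–C. In rows D–H it reads
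$$(1+u-z)\,a=\rho(y-u)\,b,\qquad(1+\rho u-\sigma y)\,b=(y-u)\,a.\tag{2.2}$$
There are three cases.

*Witt index two.* Here $T=2U\oplus\langle2t\rangle$, and $t\in\{2,3,5,7,13\}$ by (W) and (P).

- For $t=2,3$ we get $(u,z)=(12,13)$.
- For $t=5$ we get $(u,y,z)=(\frac{120}{13},15,\frac{17}2)$, and $(a,b)=(1,3)$ solves (2.2).
- For $t=7$ the weight $48/5$ contradicts Lemma 1.2.
- For $t=13$ we have $y=7<u=\frac{120}{17}$, which is impossible.

This gives Nos. 2–4.

*Witt index one, $r^\perp$ isotropic.* Choose an isotropic vector orthogonal to a root with $\varphi(r)>0$ and apply (L). The lattice of determinant 108 is not maximal. Determinants 20 and 44 give the forbidden weights $35/3$ and $23/3$. Determinants 12 and 36 give $(u,z)=(15,16)$ and $(10,11)$. Determinant 24 gives $(u,y,z)=(6,6,7)$, and (2.2) holds identically. These are Nos. 5, 7 and 6.

*Anisotropic $r^\perp$.* Appendix A shows that this case gives exactly Nos. 8 and 9.

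### The case $n=4$

In Witt index one, $r^\perp$ is isotropic, so (L) applies. Both lattices have $T_2\cong U\oplus A_2\oplus A_2(2)$. For determinant 60 the weight has the form $\frac5{112}(9\pm1)(25\pm1)\notin\frac12\mathbb Z$. Determinant 28 gives No. 16.

In Witt index two, $T=2U\oplus L$. By (W) we get Nos. 10 and 11, or else $q$ does not represent 1 on $L\otimes\mathbb Q$. In the latter case let $L=[e,f,g]$ with $0\le f\le e\le g$ and $e\ge2$.

Let $w\in L$ be primitive with $t=q(w)\le\frac14\det L$. A generator $v$ of $w^\perp\cap L^*$ has $q(v)=t/\det L\le\frac14$. So every mirror crossing $H_v$ belongs to a root orthogonal to $v$. The quasi-pullback to $H_v$ shows that $2U\oplus\langle2t\rangle$ is 2-reflective. Since $t$ is not a square, (P) and the case $n=3$ give $t\in\{2,3,5\}$.

This applies to $t=e,\ g,\ e+g-f$, and leaves nine forms. The lattices $[2,2,5]$ and $[3,3,3]$ are not maximal. The forms $[3,1,3]$, $[3,3,5]$, $[5,5,5]$ are excluded by $t=7,11,15$ respectively. The other four are Nos. 12–15.

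For Nos. 12–16 the values in Table 1 satisfy $k+1=k_0+k_1$. A root of type II in No. 15 has complement No. 5, and $12+3=15$. So these lattices are 2-reflective.

### The cases $n=5,6,7$

Now $T=2U\oplus L$. For $n\ge6$ the maximal genus of $L$ represents 2, and (W) gives Nos. 23–32. For $n=5$ it gives Nos. 17–19, unless $L\oplus\langle-2\rangle$ is anisotropic at some prime $p$. Assume this.

If $T$ has a root of type II, then $T=A_1\oplus K$, and $K$ is maximal of Witt index one. It is 2-reflective by quasi-pullback. Hence $K$ is No. 16 and $T$ is No. 22.

Otherwise $p$ is odd, $2p^2\mid\det T$, neither 8 nor $p^3$ divides $\det T$, and $-2\det T$ is a square in $\mathbb Q_p$. We have $k=12$, $\delta_2\le9/8$, and $\delta_\ell\le1+\ell^{-2}$ for odd $\ell$. So (1.1) gives $\det T\le113$, whence $\det T\in\{36,50,90\}$. For determinant 90 formula (1.1) gives $k<9$. The other two are Nos. 20 and 21.

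Again Table 1 shows that $k+1=k_0+k_1$, and in No. 22 the equation of type II is $12+3=15$. Theorem 0.1 is proved. ∎

## 3. The sublattices

**Lemma 3.1.** *Let $T_p=M\oplus\mathbb Z_pg$, where $M$ is maximal and $(g,g)$ has valuation $h$. If $T$ is 2-reflective, then $h\le2$ for $p\ge5$, $h\le3$ for $p=3$, and $h\le5$ for $p=2$.*

*Proof.* Suppose that $h$ is larger. Put $g'=g/p$, and let $T'$ be the overlattice with $T'_p=M\oplus\mathbb Z_pg'$. Then $q(g')$ is divisible by $p$, by 9 and by 8 in the three cases. Every root of $T'_p$ has the form $\nu r+xg'$, where $r$ is a root of $M$ and $\nu$ is a unit.

For $p=2$ take $\nu\equiv1\pmod4$. The reflection in $(\nu+1)r+xg'$ is integral and sends this root to $-r$. The same holds in $T_p$. So for every $p$, an invariant solution $\varphi$ depends at $p$ only on the type of $r$. Averaging shows that the same function is a solution on $T'$.

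Compare (1.2) for $T$ and $T'$ at a root $r\in M$. For $j=1,\frac34$, the number $j-x^2q(g')$ is $j$ times the square of a unit, which is $\equiv1\pmod 4$ if $p=2$. Rescaling the component in $M$ shows that the densities in $k,k_0,k_1$ are the same for both lattices. So these three numbers are $p$ times smaller for $T$.

The same is true of $k_2$. Indeed, put $K'=M\cap r^\perp$. An isotropic plane $J$ meets $K'$ in a line $\ell$. The norm of a generator of $\ell^\perp/\ell$ divides the exponent of $K'^*/K'$, which is at most $p$, or 4 if $p=2$. Hence $J$ contains a vector of $g'+2K'$, and the integral over $J$ is divided by $p$.

Comparing the two equations gives $\varphi=0$, a contradiction. ∎

Let $p$ be odd. In a given quadratic space over $\mathbb Q_p$ define the *elementary* lattices
$$I_p=U(p)\oplus(\text{maximal}),\qquad C_p(h,\pm)=\langle2p^hw\rangle\oplus(\text{maximal}),\quad h\ge2,\ \ \big(\tfrac wp\big)=\pm1 .$$
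A Jordan decomposition shows that a lattice is maximal or elementary unless its discriminant form contains an isotropic subgroup $P\cong(\mathbb Z/p)^2$.

**Lemma 3.2.** *Let $T$ contain a root and be non-maximal only at the odd prime $p$. A pair $(a,b)$ solves (1.2) for $T$ if and only if it does so for all overlattices which are elementary at $p$.*

*Proof.* Necessity is Lemma 1.2. For $P$ as above, let $T_P$ and $T_\ell$ be the overlattices attached to $P$ and to its $p+1$ lines. Their characteristic functions satisfy
$$p\,1_T=\sum_\ell1_{T_\ell}-1_{T_P}.$$
Proportionality of a divisor to $\lambda$ is a linear condition. Induction on the determinant finishes the proof. ∎

When a maximal $T_p$ is replaced by an elementary sublattice, $k$ and $k_t$ are multiplied by factors $\alpha$ and $\beta_t$. Each factor is the ratio of two local densities, divided by the index. The factors do not depend on the type of the root.

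**Lemma 3.3.** *Let $\varphi$ solve (1.2) on a non-exceptional $T$. Let $p\ge5$, let $T_p$ be maximal with $\operatorname{rk}T_p^0=2l+1\ge5$, and write $\delta_p(T,1)=1+\eta p^{-l}$. Then $\varphi$ remains a solution on $I_p$ if and only if $\eta=-1$, $\varphi$ is constant, and $k=\frac12(p^l-1)\varphi$.*

*Proof.* By (1.3), $\alpha=\frac{p^{l-1}+\eta}{p^l+\eta}$ and $\beta_0=\beta_1=\frac{p^{l-1}-\eta}{p^l-\eta}$. The equation $\alpha k+\varphi(r)=\beta_0(k+\varphi(r))$ is equivalent to $2k=-\eta(p^l+\eta)\varphi(r)$. ∎

*Proof of Theorem 0.2.* By Lemmas 3.1 and 3.2 we have to test $I_p$, $C_p(2,\pm)$ and $C_3(3,\pm)$.

**Step 1. Root lattices with $n\ge5$.** If $T_p^0$ contains $2U\oplus A_1$, then $T\cong2U\oplus L$, where the genus of $L$ represents 2. Since $L$ is not maximal at $p$, (W) excludes it. This applies whenever $\operatorname{rk}T_p^0\ge6$, and also to $I_3$ in No. 17.

For $p\ge5$ there remain $I_p$ with $n=5$, and $I_5$ in No. 23. Lemma 3.3 requires $k=(p^3-1)/2$ with $\varphi=1$. This holds only in No. 23. The other cases with $p=3$ are in Step 5.

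**Step 2. Nos. 10, 12–16 and 20–22.** Here $k\in\{12,15,45\}$. Let $p\nmid\det T$ be odd. For suitable signs,
$$\alpha=\frac{p^2\pm1}{p^3\pm1}\quad(n=4),\qquad\alpha=\frac{p^2+\eta}{p^3+\eta},\ \ \frac{p^3-\eta}{p(p^3+\eta)}\ \text{ or }\ \frac1p\quad(n=5).$$
Unless $\alpha=1/p$, its reduced denominator contains a prime factor $\equiv1\pmod3$ of $p^2\pm p+1$. This contradicts Lemma 1.2. If $\alpha=1/p$, then $p=3$ and we are in No. 21 or 22. Then $\beta_0=\frac27$ and $\beta_1=\frac5{14}$, and (1.2) fails because $4+1>13\cdot\frac5{14}$.

Now let $p\mid\det T$, $p\ge5$. In Nos. 13, 14, 16, 21, Lemma 3.3 applies with $l=2$ and $\eta=-1$. It admits $I_5$ and excludes $I_7$. For $C_p(2,\pm)$ the new weight has $p$ in its denominator. In No. 22 all three new weights have 19 in the denominator.

**Step 3. No. 11, $p\ge5$.** The two equations give
$$\frac bk=\frac{\beta_0-\alpha}{1-\beta_0},\qquad(1-\beta_0)\,b=(1+15\beta_0-16\beta_1)\,a.$$
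Put $\epsilon=(\frac{-1}p)$. For $I_p$ the first is $b/k=(p+\epsilon)/(p^3-\epsilon)$. If $p\ge7$ it gives $b<a$, while $\beta_1\le\beta_0$ gives $b\ge a$. If $p=5$, the two values of $b/a$ are $9/5$ and $7/3$.

For $C_p(2,\pm)$, either $\beta_0<\alpha$, or the first equation gives $b\le a/4$ and the second gives $b\ge2a/3$. So none of these lattices occurs.

**Step 4. Nos. 2–9, $p\ge5$.** Let $p\nmid\det T$. Lemma 3.3 admits only $I_5$ in Nos. 2 and 3.

For $C_p(2,\pm)$ we have $\alpha=\frac{p^2\pm1}{p(p^2+\chi(p))}$ and $\beta_t\le\frac1{p-1}$. So (1.2) implies $k>11\max\varphi$, which leaves Nos. 2, 3, 5. Lemma 1.2 forces $p\mid k$, which leaves No. 5 with $p=5$ and $\alpha=\frac15$. There the new values are $(k;k_0,k_1)=(3;1,\frac52)$, and (1.2) fails.

In No. 4 the lattice $I_5$ has $(\alpha,\beta_0,\beta_1)=(\frac16,\frac13,0)$, and both equations hold. For $C_5(2,\pm)$ the equation of type II would read $6=2$ or $5=3$. In No. 9, $I_5$ has no roots, and $C_5(2,\pm)$ have weights $\frac25$ and $\frac35$.

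**Step 5. The prime 3, non-exceptional case.** For the rows not yet treated, (1.3) and (1.4) give the following triples $(k;k_0,k_1)$. Solutions are in bold. The letter W refers to Step 1, and $*$ means that the equation of type II has no non-zero solution with $a,b\ge0$. In Nos. 6, 11, 18 that equation otherwise forces $(a,b)=(1,3)$.

|No.|$I_3$|$C_3(2,+)$|$C_3(2,-)$|
|---|---|---|---|
|2, 4, 12|**3; 18/5, 2/5**|5; 18/5, 8/5|4; 9/5, 8/5|
|3|**3; 0, 4**|**3; 2, 2**|**6; 1, 6**|
|5|**6; 3, 4**|**6; 1, 6**|**3; 2, 2**|
|6|**6; 6, 1**|$*$|**3; 4, 0**|
|7|**5; 0, 6**|$k=5/3$|$k=10/3$|
|8|no roots|2; 3/2, 1|1; 0, 1|
|9|$k=4/5$|$k=8/15$|$k=2/3$|
|10|**18; 3, 16**|**12; 3, 10**|**15; 6, 10**|
|11|**15; 54/5, 26/5**|$*$|**12; 9, 4**|
|13, 15|**3; 3, 1**|5; 3, 5/2|4; 3/2, 5/2|
|18|**12; 60/7, 31/7**|W|W|
|19|**15; 9, 7**|W|**12; 15/2, 11/2**|
|20|**3; 42/13, 10/13**|5; 42/13, 28/13|4; 21/13, 28/13|
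|25|**15; 126/13, 82/13**|W|**12; 105/13, 64/13**|
|27|**12; 105/13, 64/13**|W|W|
|32|**12; 33/4, 19/4**|W|W|

When there are roots of type II, the bold entries also satisfy their equation $\alpha k+3=\beta_0(k+3)$.

The lattice $C_3(3,\pm)=\langle54w\rangle\oplus M$ has index 3 in $\langle6w\rangle\oplus M$, which is maximal or $I_3$. The step down divides $k$ and $k_0$ by 3. So a solution must vanish on roots of type II, and the new value $k_1'$ must satisfy $3k_1'-k_1=2a$.

By (1.4), $3k_1'-k_1$ is positive only if $M^1\cong\langle2\rangle$. Among the remaining cases this occurs in Nos. 2, 7, 12, 20, 25. There it equals $\frac45,\frac65,\frac25,\frac2{13},\frac2{13}$ respectively. So level 27 does not occur.

**Step 6. No. 1.** The right side $k_0+k_1+k_2$ of (1.2) is
$$(6a+2b)+16a+(9a+3b)\quad\text{(type I)},\qquad12a+0+(18a+6b)\quad\text{(type II)}.$$
The density $\delta_p(K,0)$ equals $1+1/p$ for the maximal lattice and for $C_p(2,\pm)$. It equals 2 for $I_p$ and $C_p(3,\pm)$.

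For $I_p$ with $p\ge5$ we have $\alpha=\frac{p+1}{p^2+1}$, $\beta_0=\beta_1=\frac1{p+1}$ and $\beta_2=\frac2{p+1}$. The difference of the two equations is $(p-3)b=(p+9)a$. Substituting back gives
$$p(p-3)(p-5)(p-7)=0 .$$
So $I_5$ occurs with $b=7a$, and $I_7$ with $b=4a$.

For $C_p(2,\pm)$ with $p\ge5$, let $\varepsilon$ be the sign of $T_p^0$. Then
$$\alpha=\frac{p^2-\varepsilon}{p(p^2+1)},\quad\beta_0=\frac1{p-\varepsilon(\frac{-1}p)},\quad\beta_1=\frac1{p-\varepsilon(\frac{-3}p)},\quad\beta_2=\frac1p .$$
The equation of type II forces $b\le\frac32a$, and that of type I forces $b\ge2a$. So there is no solution.

For $p=3$ the factors and solutions are:

|lattice|$\alpha$|$\beta_0,\beta_1,\beta_2$|solutions|
|---|---|---|---|
|$I_3$|2/5|1/4, 7/16, 1/2|all $(a,b)$|
|$C_3(2,+)$|4/15|1/4, 1/4, 1/3|$b=3a$|
|$C_3(2,-)$|1/3|1/2, 1/4, 1/3|$b=3a$|
|$C_3(3,+)$|2/15|1/12, 1/8, 1/6|none|
|$C_3(3,-)$|2/15|1/12, 3/16, 1/6|$b=0$|

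**Step 7. Conclusion.** Suppose that $T$ is non-maximal at two primes. We may assume that it is elementary at both.

- In Nos. 2, 3, 13 the change at 3 lowers the weight below 12, and Lemma 3.3 excludes $I_5$.
- In No. 4 the equation of type II would read $\frac12+3=2$.
- In No. 1 the ratios $b/a$ are compatible only for $I_3$ with $I_5$ or $I_7$. The first pair gives $13=\frac{21}2$ at a root of type II. The second gives the weight $\frac{16}5$.

So only one prime occurs.

Finally, a Jordan component of scale $p^h$, $h\ge2$, yields an overlattice $C_p(h,\pm)$ for each square class that it represents. Conversely, the values of the discriminant form of an overlattice are among those of $T$. Hence the shapes in Table 1 describe exactly the lattices whose elementary overlattices have a common solution. Lemma 3.2 completes the proof. ∎

*Proof of Theorem 0.3.* For $n\ge8$ this is visible from [W2]. For $n\le7$, enlarge $T$ at 2 to a maximal lattice and apply Theorems 0.1 and 0.2. The odd part of the level then divides 27, 15 or 7.

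Suppose that the level is divisible by 128. Then $T_2$ has an odd Jordan component of scale at least 64, or an even one of scale at least 128. An even binary block of scale $2^{h+1}$ is contained in an odd block of scale $2^h$. So $T$ has an overlattice as in Lemma 3.1 with $p=2$ and $h\ge6$, which is impossible. ∎

## 4. Applications and the perspective

On each of the 45 lattices choose a form with positive multiplicities on all roots. For No. 1 take $\chi_{35}$. The Koecher principle gives the following statement. It applies in particular to every automorphic correction of a Lorentzian Kac–Moody algebra whose denominator is 2-reflective.

**Corollary 4.1.** *Every 2-reflective automorphic form with $n\ge3$ divides a power of one of these 45 forms.*

A mirror is compact modulo the arithmetic group exactly when $r^\perp$ is anisotropic. The zero set of a form in the Baily–Borel compactification is the closure of its divisor. This gives the next result.

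**Corollary 4.2.** *A 2-reflective form with $n\ge3$ vanishes at no cusp if and only if its lattice has finite index in $A_1\oplus\mathcal O_6$ or $A_1\oplus\mathcal O_{10}$. The second lattice carries a form of weight 2 with simple zeros on all mirrors of roots.*

The lattice $(A_1\oplus\mathcal O_{10})(-1)$ embeds primitively in the K3 lattice [N2]. So this form of weight 2, like $\chi_{35}$, is the discriminant of a moduli space of K3 surfaces of Picard rank 17. Unlike $\chi_{35}$, it has no real roots at any cusp.

What remains of the problem of [GN1] is to solve (1.2) for the finitely many sublattices of even index permitted by Theorems 0.2 and 0.3. There the roots of type II may form several orbits. We have not carried out this computation.

## Appendix A. Compact mirrors in signature $(3,2)$

Let $T$ be maximal and 2-reflective with $n=3$, and let $r^\perp$ be anisotropic at $p_0$. Then $\chi(p_0)=1$. Either $p_0=2$ and we are in row F, or $p_0$ is odd and $p_0^2\mid\det T$. We use throughout that the number of ramified primes is even.

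**Rows A–C.** By Lemma 1.2, $uz=k(k+1)$ with $k\in\frac12\mathbb Z$ and $k\ge1$. So $uz\ge2$.

In (2.1) the primes 2 and 3 together contribute at most 660. They contribute at most 240 if $3\mid\det T$, and at most 30 if $p_0=3$. A prime $p\ge5$ contributes a factor at most $1/(p-1)$ if $p\mid d$, and $1/(p^2+1)$ if $p^2\mid\det T$. The cases with $uz\ge2$ are therefore:

|$(p_0,d)$|(3,7)|(3,10)|(3,22)|(5,6)|(5,14)|(7,2)|
|---|---|---|---|---|---|---|
|$uz$|9/2|12/5 or 66/13|150/61|36/13 or 66/13|30/13|38/5|

None of these numbers has the form $k(k+1)$.

**Rows D–H.** In rows D–G, equations (2.2) imply $y\ge u$ and
$$1\le z-u+\rho(y-u)^2.\tag{A.1}$$
In row H, look at a root of largest multiplicity. We get
$$1\le z-u+\tfrac12(y-u)_+\quad\text{or}\quad1\le(y-u)_++\tfrac23y-\tfrac12u.\tag{A.2}$$

Let $N$ be the part of $\det T$ prime to 6. Put
$$G=\prod_{p\ge5,\ p\nmid N}(1+p^{-2})\prod_{p\mid N}(1+p^{-1}),\qquad H=\frac9{\pi^2}\prod_{p^2\mid N}(1-p^{-1}).$$
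Formulas (1.1) and (1.3) give
$$z\le z^*G/\sqrt N,\qquad y\le y^*G/\sqrt N,\qquad u\ge u^*H/\sqrt N .$$
In row F the constants are as follows. The sign is $\varepsilon_3$ if $3\mid d$, and $\chi(3)$ otherwise.

|3-part of $\det T$, sign|1, +|1, −|3, +|3, −|9, +|9, −|
|---|---|---|---|---|---|---|
|$z^*$|12.07|9.60|6.18|7.60|2.75|5.21|
|$y^*$|13.16|16.45|5.70|11.40|6.58|3.29|
|$u^*$|10.96|8.77|5.06|6.33|2.19|4.38|

In rows D, E, G, H the triple $(z^*,y^*,u^*)$ is multiplied by $(2,1,\frac52)$, $(2,\frac53,\frac52)$, $(1,\frac13,1)$, $(1,\frac12,1)$ respectively.

We have $G\le1.15N^{1/17}$ and $H\ge0.88N^{-1/17}$. So (A.1) and (A.2) give $N<200$ if $p_0\le3$. If $p_0\ge5$ they give $N<1000$, where $p_0^2\mid N$. Now substitute the actual $G$ and $H$ for these $N$, subject to $\chi(p_0)=1$ and the parity condition. At most the following cases remain, and for them we list the exact values from (2.1).

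|row|$d$|ramified primes|$u$|$y$|$z$|
|---|---|---|---|---|---|
|F|1|2, 3|12/5|6|5/2|
|F|1|2, 5|24/13|3|11/4|
|F|1|2, 7|36/25|2|11/6|
|F|17|2, 17|2|4|5/2|
|F|33|2, 3|108/61|10/3|20/9|
|F|105|2, 3|324/325|2|67/54|
|F|105|2, 3, 5, 7|9/8|16/9|23/18|
|H|7|2, 3|96/125|9/8|17/16|

The system (2.2) has a non-zero solution only if
$$(1+u-z)(1+\rho u-\sigma y)=\rho(y-u)^2 .$$
This holds in the first two lines and in no other. The solutions there are $(a,b)=(1,3)$ with $k=3$, and $(a,b)=(1,1)$ with $k=2$. The lattices are $A_1\oplus\mathcal O_6$ and $A_1\oplus\mathcal O_{10}$. ∎
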